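\documentclass[12pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\title{Non-normal Base Change along Radical Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\Zb}{\overline{\Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
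\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\maketitle

\section{Introduction}
We prove cases of base change for $\GL_n$, for every $n$, along extensions such as $\Q(\sqrt[p]{2})/\Q$. These extensions are not Galois, and the larger field is neither totally real nor CM. The automorphic representations that we lift are regular algebraic, polarizable and cuspidal.{\renewcommand{\thefootnote}{}\footnote{\textit{Mathematics Subject Classification.} 11F70, 11F75, 11F80.}}

\subsection{Motivation}
Let $E/F$ be an extension of number fields and $\pi$ a cuspidal automorphic representation of $\GL_n(\A_F)$. Langlands' functoriality conjecture predicts that $\pi$ has a \emph{base change} to $E$. This is an automorphic representation $\Pi$ of $\GL_n(\A_E)$ such that, for almost all places $w\mid v$, the Satake parameter of $\Pi_w$ is the $f(w/v)$-th power of that of $\pi_v$. Langlands \cite{Lan} and Arthur and Clozel \cite{AC} proved this when $E/F$ is a tower of cyclic extensions.

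The conjecture is open for non-normal extensions, even when the Galois closure is solvable. The first example shows why. Take $E=F(\sqrt[p]{a})$ and $L=E(\zeta_p)$. One can lift $\pi$ to $L$ through $F(\zeta_p)$, and then descend along the cyclic extension $L/E$ (see \cite{CR} for descent in general). The result has the expected Satake parameter at the places that split in $L$. At any other place, each eigenvalue is known only up to a root of unity, and the comparison of trace formulas says nothing about these roots of unity. Langlands met the same obstacle in the tetrahedral case of Artin's conjecture.

In small rank it can be removed by converse theorems and other transfers. Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} treated non-normal cubic extensions for $\GL_2$, and Wang \cite{Wa} recently treated quartic extensions with group $A_4$ for $\GL_2$ and $\GL_3$. Automorphy lifting theorems give another approach, by which Dieulefait \cite{Di} lifted classical newforms to totally real fields. That approach needs $p$-adic Galois representations for automorphic forms over the larger field. They are not known to exist over a field such as $\Q(\sqrt[p]{2})$. We are not aware of a published result that gives base change to $\Q(\sqrt[p]{a})$, $p\ge5$, for a general cuspidal representation of any rank $n\ge2$.

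\subsection{Statement of results}
Call $E/F$ \emph{$p$-radical} if there is a tower
\[ F=E_0\subset E_1\subset\dots\subset E_u=E,\qquad E_j=E_{j-1}(\alpha_j),\quad \alpha_j^p\in E_{j-1},\quad [E_j:E_{j-1}]=p. \]
A finite set $\Sigma$ of rational primes is \emph{adapted} to $E/F$ if it contains $p$ and the primes ramified in $F$, and every $\alpha_j$ is a unit at the places not above $\Sigma$. We write $r(\pi)$ for the $p$-adic Galois representation attached to $\pi$ and to some isomorphism $\Qb\cong\C$, and $\bar r(\pi)$ for its semisimplified reduction.

\begin{thm}\label{main}
Let $F$ be a totally real or CM field, and let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\A_F)$, $n\ge2$. Let $p>n$ be a prime such that $\bar r(\pi)(G_{F(\zeta_p)})$ is adequate.

Then $\pi$ has a cuspidal base change $\Pi$ to every $p$-radical extension $E/F$. If $\Sigma$ is adapted to $E/F$ and $\pi$ is unramified outside $\Sigma$, then $\Pi$ is unramified with the predicted Satake parameter at every finite place not above $\Sigma$.
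\end{thm}

Adequacy is meant as in \cite{Th1}. It includes irreducibility, and for $p\ge 2n+2$ it is equivalent to irreducibility, by the appendix to \cite{Th1}. Every $\pi$ therefore satisfies the hypothesis for many primes.

\begin{cor}\label{density}
Let $\pi$ be any regular algebraic, polarizable, cuspidal representation of $\GL_n(\A_F)$, with $F$ totally real or CM. For $p$ in a set of primes of positive Dirichlet density, $\pi$ has a cuspidal base change to every $p$-radical extension of $F$. If $\pi$ is essentially square-integrable at some finite place, this holds for a set of density one.
\end{cor}
\begin{proof}
The representation $r(\pi)$ is irreducible for a set of $p$ of positive density \cite[Theorem D]{PT}. If $\pi_v$ is essentially square-integrable, then $r(\pi)$ is irreducible whenever $v\nmid p$, since it is semisimple and its Weil--Deligne representation at $v$ is indecomposable. Outside a set of $p$ of density zero, irreducibility of $r(\pi)$ implies that of $\bar r(\pi)|_{G_{F(\zeta_p)}}$ \cite[Proposition 5.3.2]{BLGGT}. Now apply Theorem \ref{main}.
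\end{proof}

\begin{rem}
The theorem gives a weak lift: we do not determine $\Pi_w$ at a place above $\Sigma$ that does not split in $E(\zeta_p)$. We also do not know how to remove the hypothesis on $\bar r(\pi)$. For $\pi$ not polarizable we obtain only the partial result of Proposition \ref{separated}.
\end{rem}

\subsection{Overview of the paper}
The unknown roots of unity have order dividing $p-1$, so they remain distinct modulo $p$. We detect them by a congruence. Conjugation by $\sqrt[p]{a}$ is an automorphism of order $p$ of $\GL_{np}/F$, and its fixed group is $\GL_n/E$. In section 3 we use Tate cohomology for this automorphism to transfer Hecke eigenvalues modulo $p$ from $E$ to $F$, where Scholze's theorem \cite{Sch} applies. This use of Smith theory is due to Treumann and Venkatesh \cite{TV}, following work of Ash \cite{Ash}. We need a version with an error term independent of the level, and we prove it directly.

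In section 4 we single out one descent $\Pi$ of the lift of $\pi$ to $E(\zeta_p)$, and show that its Hecke polynomials are congruent to the expected ones. This settles every place where no two Frobenius eigenvalues differ, modulo $p$, by a nontrivial $(p-1)$-th root of unity.

To settle a remaining place, we deform $\pi$ by allowing ramification at Taylor--Wiles primes. For sufficiently ramified deformations the eigenvalues at that place move far enough apart for the congruence to apply. We then have to return to $\pi$. Section 5 proves the control theorem over $E$ that allows this. It is modelled on \cite{CG,KT,ACC,MT}, but involves no Galois representations over $E$. Section 6 carries out the limiting argument. The idea of propagating a functorial lift through a $p$-adic family also appears in \cite{Di,NT}.

\section{Notation}
Throughout, $p$ is odd and we identify $\Qb$ with $\C$. The valuation on $\Qb$ has $\val(p)=1$, and $\mathfrak a_\varepsilon$ is the ideal of elements of valuation at least $\varepsilon$. For a finite place $v$ of a number field, $q_v$ is the size of the residue field and $\Frob_v$ is a geometric Frobenius. The Artin map sends uniformizers to geometric Frobenius elements. We write $v\notin\Sigma$ when $v$ is a finite place not above $\Sigma$.

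Let $T_{v,i}$ be the spherical Hecke operator of $\GL_m$ attached to the diagonal matrix with $i$ entries $\varpi_v$ and $m-i$ entries $1$. Put
\[ P_v(X)=\sum_{i=0}^m(-1)^iq_v^{i(i-1)/2}\,T_{v,i}X^i . \]
Its value on an unramified representation $\Pi_v$ is written $P_v(\Pi)$. For a Galois representation $\rho$ we put $P_v(\rho)=\det(1-X\rho(\Frob_v))$. If $P=\prod(1-\gamma_iX)$, we put $P^{[e]}=\prod(1-\gamma_i^eX)$. The coefficients of $P^{[e]}$ are integer polynomials in those of $P$. The base change relation reads $P_w(\Pi)=P_v(\pi)^{[f(w/v)]}$.

For $\pi$ regular algebraic and cuspidal over a totally real or CM field, unramified outside $\Sigma\ni p$, we have $P_v(r(\pi))=P_v(\pi)$ for all $v\notin\Sigma$ \cite{HLTT,Sch}. If $\pi$ is polarizable, $r(\pi)$ matches $\pi_v|\det|^{(1-n)/2}$ under the local Langlands correspondence at every finite place, including monodromy (see \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}).

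\begin{thm}[{\cite[Chapter 3, Theorems 4.2 and 5.1]{AC}, \cite[Lemma VII.2.6]{HT}}]\label{cyclic}
Let $k'/k$ be cyclic of prime degree. A cuspidal representation $\pi$ of $\GL_n(\A_k)$ has an isobaric base change $\pi_{k'}$, which at every place corresponds to restriction of Langlands parameters. It is cuspidal unless $\pi$ is isomorphic to its twist by a nontrivial character of $\Gal(k'/k)$. Every $\Gal(k'/k)$-invariant cuspidal representation is the base change of a cuspidal representation, which is unique up to twists by characters of $\Gal(k'/k)$.
\end{thm}
We also write $\pi_{k'}$ for base change along a tower of such extensions. By strong multiplicity one it does not depend on the tower.

For a $p$-radical extension $E/F$ we put
\[ K=F(\zeta_p),\qquad L=E(\zeta_p). \]
Then $L/K$ is a tower of cyclic extensions of degree $p$, and $\Gal(L/E)\cong\Gal(K/F)$ is cyclic of order dividing $p-1$. If $\Sigma$ is adapted, $L$ is unramified outside $\Sigma$. For a place $v\nmid p$ of any number field, let $d_v$ be the order of $q_v$ modulo $p$. This is the residue degree of $v$ in the extension obtained by adjoining $\zeta_p$.

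\begin{lem}\label{splitting}
Let $k'=k(\alpha)$ have degree $p$, with $\alpha^p\in k$ a unit at $v\nmid p$. Then $\OO_{k'}\otimes\OO_v=\OO_v[\alpha]$. If $d_v=1$, then $v$ is split or inert in $k'$. If $d_v>1$, one place above $v$ has degree $1$ and the others have degree $d_v$.

Consequently, if $E/F$ is $p$-radical, $v\notin\Sigma$ and $d_v>1$, then exactly one place $w\mid v$ of $E$ has $d_w>1$, and it has degree $1$. The other places above $v$ have degree divisible by $d_v$.
\end{lem}
\begin{proof}
The polynomial $X^p-\alpha^p$ is separable modulo $v$. If $d_v=1$ it is split or irreducible. If $d_v>1$ it has a unique root $b$ in the residue field, and Frobenius permutes the other roots $b\zeta_p^j$ in orbits of length $d_v$. The last assertion follows by induction along the tower.
\end{proof}

Now let $k$ be totally complex, and let $U_\infty\subset\GL_m(k\otimes\R)$ be a maximal compact subgroup. A \emph{level} is a compact open subgroup $U=U_\Sigma\times\prod_{v\notin\Sigma}\GL_m(\OO_v)$ which preserves some $\Z_p$-lattice in $(k\otimes\Q_p)^m$ and acts trivially on its reduction modulo $p$. Put
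\[ \mathcal X=\GL_m(k\otimes\R)/U_\infty\R_{>0},\qquad Y_U=\GL_m(k)\backslash\big(\mathcal X\times\GL_m(\A_k^\infty)/U\big). \]
The action of $\GL_m(k)$ is free, because the stabilizers are finite and $U$ is neat. Thus $Y_U$ is a manifold, and it has the homotopy type of a finite complex. We use the following two facts.
\begin{itemize}
\item If $\Pi$ is regular algebraic and cuspidal, then $(\Pi^\infty)^U$ embeds Hecke-equivariantly in $H^*(Y_U,V)$, for an algebraic representation $V$ determined by the infinitesimal character of $\Pi_\infty$ \cite[\S3.5]{Cl}.
\item Every system of Hecke eigenvalues in $H^*(Y_U,V)$ is that of an isobaric sum of cuspidal representations \cite{Fr}.
\end{itemize}

\section{Hecke operators and Tate cohomology}
Let $\T_{k,m}$ be the polynomial ring over $\F_p$ on the $T_{v,i}$, for $v\notin\Sigma$ and $1\le i\le m$. Let $k$ be totally complex, and let $k'=k(\alpha)$ be an extension of degree $p$ with $\alpha^p\in k$ a unit outside $\Sigma$. Define a ring homomorphism
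\[ \Br:\T_{k,mp}\longrightarrow\T_{k',m},\qquad \Br\big(P_v(X)\big)=\prod_{w\mid v}P_w\big(X^{f(w/v)}\big). \]

\begin{prop}\label{smith}
For every level $U'$ for $\GL_m/k'$ there is a level $U$ for $\GL_{mp}/k$ with the following property. If $t\in\T_{k,mp}$ annihilates $H^*(Y_U,\F_p)$, then $\Br(t)^{D+1}$ annihilates $H^*(Y_{U'},\F_p)$, where $D=\dim Y_U$.
\end{prop}
\begin{proof}
Identify $G=\GL_{mp}/k$ with the group of $k$-linear automorphisms of $(k')^m$, using the basis $\alpha^ie_j$. Conjugation by the scalar $\alpha$ is an automorphism $\sigma$ of $G$ of order $p$. Its fixed group is $H=\GL_m/k'$.

\emph{The fixed locus.} At an infinite place of $k$, the eigenvalues of $\alpha$ all have the same absolute value. Choose $U_\infty$ using the orthogonal sum of the standard Hermitian forms at the places of $k'$. Then $\alpha$ is a central multiple of an element of $U_\infty$, so $\sigma$ acts on $\mathcal X$ by an isometry. The exponential map identifies $\mathcal X$ with the Hermitian matrices modulo $\R$, on which $\sigma$ acts linearly. Hence $\mathcal X^\sigma$ is the symmetric space of $H$.

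The group generated by $U'_\Sigma$ and $\alpha$ is compact modulo the centre of $G$. It therefore normalizes arbitrarily small open subgroups $U''$ of $\prod_{v\mid\Sigma}G(k_v)$. For $U''$ small enough, $U_\Sigma=U'_\Sigma U''$ defines a $\sigma$-stable level $U$ with $U\cap H=U'$. Put $Y=Y_U$ and $Y'=Y_{U'}$. Then $\sigma$ acts on $Y$, and there is a natural map $Y'\to Y^\sigma$.

This map is injective. Indeed, suppose that $\gamma\in G(k)$ carries one $\sigma$-fixed point of $\mathcal X\times G(\A_k^\infty)/U$ to another. Then $\sigma(\gamma)$ does the same, so $\sigma(\gamma)=\gamma$ by freeness. The map is also a local isometry from a complete manifold to $Y^\sigma$. So $Y'$ is a union of components of $Y^\sigma$.

\emph{Localization.} Write $H^*_\sigma$ for Borel equivariant cohomology with coefficients in $\F_p$. In degrees above $D$ it is the Tate cohomology of the cochain complex. The group $\langle\sigma\rangle$ acts freely away from $Y^\sigma$, so $H^j_\sigma(Y,Y^\sigma)=0$ for $j>D$. For such $j$ the restriction map
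\begin{equation}\label{res}
H^j_\sigma(Y)\longrightarrow H^j_\sigma(Y')=\bigoplus_bH^b(Y',\F_p)
\end{equation}
is therefore surjective.

The operator $T_{v,i}$ is $\mathrm{pr}_{1*}\mathrm{pr}_2^*$ for a $\sigma$-equivariant pair of finite covers $Y\leftarrow Z\to Y$. Here $Z$ is the quotient by $G(k)$ of the set of $(x,gU,g'U)$ with $g^{-1}g'$ in the double coset of $T_{v,i}$. So the Hecke operators act on the spectral sequence $H^a(\langle\sigma\rangle,H^b(Y,\F_p))\Rightarrow H^{a+b}_\sigma(Y)$. It has at most $D+1$ nonzero rows, so $t^{D+1}$ annihilates $H^*_\sigma(Y)$. It remains to show that \eqref{res} intertwines $T_{v,i}$ with $\Br(T_{v,i})$.

\emph{The Hecke operators.} Let $M=\OO_{k'}^m\otimes\OO_v$. The fibre of $\mathrm{pr}_1$ over a point of $Y'$ is the set of lattices between $\varpi_vM$ and $M$ of colength $i$, and $\sigma$ acts on it through multiplication by $\alpha$. The cover $\mathrm{pr}_1^{-1}(Y')$ is the disjoint union of a part fixed by $\sigma$ and a part on which $\sigma$ acts freely. The free part has no equivariant cohomology in degrees above $D$, so it contributes nothing. By Lemma \ref{splitting}, the fixed lattices are the $\OO_{k'}$-submodules. Hence the fixed part induces the operator
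\[ \sum_{\sum f(w/v)\,i_w=i}\ \prod_{w\mid v}T_{w,i_w} \]
on $H^*(Y',\F_p)$. To identify this with $\Br(T_{v,i})$ we need the congruence
\[ (-1)^iq_v^{i(i-1)/2}\equiv\prod_{w\mid v}(-1)^{i_w}q_w^{i_w(i_w-1)/2}\pmod p . \]
If $d_v=1$, it holds because all the degrees $f(w/v)$ are odd. If $d=d_v>1$, let $w_1$ be the place of degree one and write $i=i_{w_1}+dJ$. The congruence reduces to
\[ (-1)^{dJ}q_v^{dJ(dJ-1)/2}\equiv(-1)^J . \]
For $d$ odd, the exponent of $q_v$ is a multiple of $d$. For $d$ even, $q_v^{d/2}\equiv-1$ and $dJ-1$ is odd. So it holds in both cases.
\end{proof}

We use determinants in the sense of Chenevier \cite{Ch}. The next theorem is stated in our normalization, which differs from Scholze's by at most a duality and a cyclotomic twist. It is unconditional in this form.

\begin{thm}[{\cite[Theorem 5.4.1 and Remark 5.4.6]{Sch}}]\label{scholze}
Let $F$ be a CM field containing an imaginary quadratic field, and let $\Sigma$ contain $p$ and the primes ramified in $F$. There is an integer $N_0$, depending only on $m$ and $[F:\Q]$, with the following property. For each level $U$ and each $i$ there is an ideal $J_i\subset\T_{F,m}$ of finite index such that $J_i^{N_0}$ annihilates $H^i(Y_U,\F_p)$, and there is a continuous $m$-dimensional determinant $\mathcal D$ of $G_{F,\Sigma}$ over $\T_{F,m}/J_i$ with $\mathcal D(1-X\Frob_v)=P_v(X)$ for all $v\notin\Sigma$.
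\end{thm}

\begin{cor}\label{det}
Let $F$ be as in Theorem \ref{scholze}, and let $E/F$ be $p$-radical with $\Sigma$ adapted. There is $\varepsilon>0$, depending only on $n$ and $[E:\Q]$, with the following property. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_E)$, unramified outside $\Sigma$. Then there are a ring of integers $\OO'$ of a finite extension of $\Q_p$ and a continuous determinant $\mathcal D$ of $G_{F,\Sigma}$ over $\OO'/(\mathfrak a_\varepsilon\cap\OO')$, of dimension $n[E:F]$, with
\[ \mathcal D(1-X\Frob_v)=\prod_{w\mid v}P_w(\Pi)\big(X^{f(w/v)}\big)\qquad(v\notin\Sigma). \]
\end{cor}
\begin{proof}
Choose $\OO'$, a level $U'$ and an $\OO'$-lattice $\V$ in $V$ such that $\Pi$ contributes to some $H^j(Y_{U'},\V)[1/p]$ and $\V/p$ is constant. There is a primitive eigenvector for $\Pi$ in the torsion-free quotient of $H^j(Y_{U'},\V)$, and $H^j(Y_{U'},\V)/p$ embeds in $H^j(Y_{U'},\F_p)\otimes\V/p$. So the eigenvalues of $\Pi$ define a homomorphism $\T_{E,n}\to\OO'/p$ which kills the annihilator of $H^*(Y_{U'},\F_p)$.

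Compose it with the maps $\Br$ along the tower, to get $\varphi:\T_{F,n[E:F]}\to\OO'/p$. Proposition \ref{smith} gives a level $U$ and an integer $c$ such that $\varphi(t)^c=0$ whenever $t$ annihilates $H^*(Y_U,\F_p)$. Here $c$ and $D=\dim Y_U$ are bounded in terms of $n$ and $[E:\Q]$.

For $0\le i\le D$ choose $t_i\in J_i$ such that $\varphi(t_i)$ has minimal valuation. Then $\varphi(\prod_it_i)^{cN_0}=0$. So for some $i$, the set $\varphi(J_i)$ lies in $\mathfrak a_\varepsilon$, where $\varepsilon=1/(cN_0(D+1))$. Push forward the determinant over $\T_{F,n[E:F]}/J_i$.
\end{proof}

\section{The normalized descent}
In this section $F$ is totally real or CM, $E/F$ is $p$-radical and $\Sigma$ is adapted. We assume:
\begin{itemize}
\item[$(*)$] $\pi$ is a regular algebraic cuspidal representation of $\GL_n(\A_F)$ with $n<p$, unramified outside $\Sigma$, and $r=r(\pi)$ has $\bar r|_{G_K}$ irreducible.
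\end{itemize}
An irreducible representation of dimension less than $p$ stays irreducible on a normal subgroup of index $p$, by Clifford theory. Hence $\bar r|_{G_L}$ is irreducible. Theorem \ref{cyclic} then shows that $\pi_L$ exists and is cuspidal, because a self-twist at any stage would make $r|_{G_L}$ reducible. Schur's lemma gives the following, which we use several times:
\begin{itemize}
\item[(U)] if $\chi,\chi'$ are characters of $\Gal(L/E)$ and $P_w(\bar r\otimes\chi)=P_w(\bar r\otimes\chi')$ for almost all places $w$ of $E$, then $\chi=\chi'$.
\end{itemize}

\begin{defn}
A \emph{descent} is a cuspidal representation $\Pi$ of $\GL_n(\A_E)$ with $\Pi_L\cong\pi_L$.
\end{defn}
A descent is regular algebraic and unramified outside $\Sigma$, and it satisfies
\begin{equation}\label{power}
P_w(\Pi)^{[d_w]}=P_w(r)^{[d_w]}\qquad(w\notin\Sigma).
\end{equation}
In particular $P_w(\Pi)$ has coefficients in $\Zb$, and it equals $P_w(r)$ if $d_w=1$.

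\begin{defn}
A descent is \emph{normalized} if $P_w(\Pi)$ reduces to $P_w(\bar r)$ for every $w\notin\Sigma$.
\end{defn}

\begin{prop}\label{cong}
Every descent has a unique normalized twist by a character of $\Gal(L/E)$. There is $\varepsilon>0$, depending only on $n$ and $[E:\Q]$, such that a normalized descent $\Pi$ satisfies
\[ P_w(\Pi)\equiv P_w(r)\pmod{\mathfrak a_\varepsilon}\qquad(w\notin\Sigma). \]
\end{prop}
\begin{proof}
Let $\Pi$ be a descent. By (U), it is enough to find a character $\chi$ of $\Gal(L/E)$ with
\begin{equation}\label{twisted}
P_w(\Pi)\equiv P_w(r\otimes\chi)\pmod{\mathfrak a_\varepsilon}\qquad(w\notin\Sigma).
\end{equation}

Suppose first that $F$ contains an imaginary quadratic field. Choose a prime $\ell\notin\Sigma$ that splits completely in $L$, and a quadratic character $\eta$ of $G_E$ that ramifies at exactly one place above $\ell$. Let $\Sigma_\eta$ be the union of $\Sigma$ and the primes above which $\eta$ ramifies. Put
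\[ \rho=\Ind_{G_E}^{G_F}(r\otimes\eta). \]
Then $\bar\rho|_{G_K}$ is absolutely irreducible. Indeed, $G_K$ permutes the $[E:F]$ summands of the induced representation transitively, and each is irreducible under its stabilizer. Moreover an inertia element above $\ell$ acts as $-1$ on one summand and as $1$ on the others, so the projectors onto the summands lie in the image of the group algebra of $G_K$.

Apply Corollary \ref{det} to $\Pi\otimes\eta$ and $\Sigma_\eta$. We get a determinant $\mathcal D$ over a finite local ring $B=\OO'/(\mathfrak a_\varepsilon\cap\OO')$. Enlarge $\OO'$ so that $\rho$ and the reduction of $\mathcal D$ are defined over it. If $v\notin\Sigma_\eta$ and $d_v=1$, then $\mathcal D(1-X\Frob_v)=P_v(\rho)$ by \eqref{power}. By Chebotarev's theorem, $\mathcal D$ agrees with the determinant of $\rho$ on $G_K$. So $\mathcal D$ is residually absolutely irreducible.

By \cite[Theorem 2.22]{Ch}, $\mathcal D$ comes from a representation $\rho'$ over $B$, and after conjugation $\rho'|_{G_K}=\rho|_{G_K}$. The commutant of $\rho(G_K)$ is $B$. Hence $\rho'=\rho\otimes\chi$ for a character $\chi$ of $\Gal(K/F)$. Its order is prime to $p$, so it lifts to $\OO'$.

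Let $v\notin\Sigma_\eta$ have $d_v>1$. We obtain
\[ \prod_{w\mid v}P_w(\Pi\otimes\eta)\big(X^{f(w/v)}\big)=\prod_{w\mid v}P_w(r\otimes\eta\chi)\big(X^{f(w/v)}\big)\quad\text{in }B[X]. \]
By Lemma \ref{splitting}, all places $w\mid v$ but one have $d_w=1$, and for these the factors on the two sides agree. They are units in $B[[X]]$, so we can cancel them. The remaining place has degree one. This proves \eqref{twisted} for $w\notin\Sigma_\eta$. By (U), $\chi$ does not depend on $\eta$. Since $\eta$ can be chosen unramified above any given prime, \eqref{twisted} holds for all $w\notin\Sigma$.

For general $F$, let $\ell\notin\Sigma$ be a prime with $\ell\equiv3\pmod4$, and put $F_\ell=F(\sqrt{-\ell})$. This field is ramified above $\ell$, so it is linearly disjoint over $F$ from the compositum of $L$ and the field cut out by $\bar r$. The first case applies to $\Pi_{EF_\ell}$ and gives a character $\chi_\ell$ of $\Gal(LF_\ell/EF_\ell)=\Gal(L/E)$. By (U) over $F_\ell F_{\ell'}$, we have $\chi_\ell=\chi_{\ell'}$. Every $w\notin\Sigma$ splits in some $EF_\ell$, and \eqref{twisted} follows.
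\end{proof}

\begin{prop}\label{unique}
There is exactly one normalized descent.
\end{prop}
\begin{proof}
We use induction on $[K:F]$. If $K=F$ the descent is $\pi_L$. Otherwise choose $F\subset F_1\subset K$ with $[F_1:F]$ prime. The field $F_1$ is totally real or CM, so $\pi_{F_1}$ has a unique normalized descent $\Pi_1$ over $EF_1$. Its conjugates under $\Gal(EF_1/E)$ are also normalized descents, so $\Pi_1$ is invariant. By Theorem \ref{cyclic} it is the base change of a cuspidal representation over $E$. This is a descent, and Proposition \ref{cong} gives a normalized twist.

Any two normalized descents have base change $\Pi_1$. They therefore differ by a character of $\Gal(EF_1/E)$, which is trivial by (U).
\end{proof}

For an $n\times n$ matrix $A$ with eigenvalues $\gamma_1,\dots,\gamma_n$, put
\[ \Theta(A)=\prod_{\zeta^{p-1}=1,\ \zeta\ne1}\ \prod_{i,j}(\gamma_i-\zeta\gamma_j). \]
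This is a conjugation-invariant polynomial over $\Z$ in the entries of $A$. It is nonzero modulo $p$, since $\Theta(1)=(p-1)^{n^2}$.

\begin{prop}\label{separated}
Let $\Pi$ be the normalized descent and $w\notin\Sigma$. If $\val\Theta(r(\Frob_w))<\varepsilon$, then $P_w(\Pi)=P_w(r)$.
\end{prop}
\begin{proof}
Write $P_w(r)=\prod(1-\gamma_iX)$. By \eqref{power}, $P_w(\Pi)=\prod(1-\xi_i\gamma_iX)$ with $\xi_i^{p-1}=1$. Suppose that some $\xi_i\ne1$. By Proposition \ref{cong}, the product $\prod_j(\xi_i\gamma_i-\gamma_j)$ lies in $\mathfrak a_\varepsilon$. It divides $\Theta(r(\Frob_w))$, which is a contradiction.
\end{proof}

\section{Taylor--Wiles primes over $E$}
In this section $E$ is any totally complex field and $n<p$. Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\lambda$ and residue field $\F$. Fix a level $U$ for $\GL_n/E$ and a $U$-stable $\OO$-lattice $\V$ in an algebraic representation. Fix also a finite set $\W$ of places outside $\Sigma$, and a maximal ideal $\m$ of $\T_\W=\OO[T_{w,i}:w\in\W]$.

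\begin{defn}
A \emph{Taylor--Wiles datum} is a finite set $Q$ of places outside $\Sigma\cup\W$, each with $q_w\equiv1\pmod p$, together with an integer $1\le b\le n$ and a tuple $\beta\in(\F^\times)^n$ for each $w\in Q$. The last $b$ entries of $\beta$ must be equal to each other and different from the first $n-b$.
\end{defn}

Fix $w\in Q$. Let $U_0(w)\subset\GL_n(\OO_w)$ consist of the matrices that are block upper triangular modulo $\varpi_w$, with blocks of sizes $(n-b,b)$. Let $\Delta_w$ be the maximal $p$-group quotient of the units of the residue field. Let $U_1(w)$ be the kernel of the map $U_0(w)\to\Delta_w$ given by the determinant of the second block. At both levels consider the double coset operators
\[ A_j=[\diag(\underbrace{\varpi_w,\dots,\varpi_w}_j,1,\dots,1)]\quad(1\le j\le n-b),\qquad
B_j=[\diag(1,\dots,1,\underbrace{\varpi_w^{-1},\dots,\varpi_w^{-1}}_j)]\quad(1\le j\le b). \]

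Both groups have Iwahori decompositions for the standard parabolic $MN$ of type $(n-b,b)$, and these diagonal matrices are positive for it. The following facts then come from \cite[\S\S6--7]{BK}. The operators commute with each other and with $\Delta_w$, because the Hecke algebra of $U_1(w)\cap M$ in $M$ is commutative. They have the same coset representatives at the two levels. For a smooth representation in characteristic zero, the $U_1(w)$-invariants surject onto the $(U_1(w)\cap M)$-invariants of the unnormalized Jacquet module. This surjection takes the operator of a positive element $z$ to $\delta_{MN}(z)^{-1}$ times the corresponding operator for $M$.

Put $\Delta_Q=\prod_{w\in Q}\Delta_w$, and let $U_0(Q)$ and $U_1(Q)$ be the corresponding subgroups of $U$. Write $e_j$ for the elementary symmetric polynomials. Let $\n$ be the maximal ideal generated by $\lambda$, the augmentation ideal of $\OO[\Delta_Q]$, and the elements
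\[ A_j-e_j(\beta_1,\dots,\beta_{n-b}),\qquad B_j-e_j(\beta_{n-b+1}^{-1},\dots,\beta_n^{-1})\qquad(w\in Q). \]

\begin{lem}\label{vector}
Let $\Pi_w$ be irreducible and generic. Suppose that the parameter of $\Pi_w|\det|^{(1-n)/2}$ has trivial monodromy and is a sum of characters $\chi_1,\dots,\chi_n$ of $E_w^\times$, where $\gamma_i=\chi_i(\varpi_w)$ reduces to $\beta_i$. Suppose that the first $n-b$ characters are unramified, and that the last $b$ restrict to $\OO_w^\times$ as one character $\theta$ of $\Delta_w$. Then $\Pi_w^{U_1(w)}$ contains a common eigenvector on which $\Delta_w$ acts by $\theta$, and whose eigenvalues for the $A_j$ and $B_j$ reduce to those prescribed by $\n$.
\end{lem}
\begin{proof}
Since $\Pi_w$ is generic, it is the full normalized induction from $MN$ of $\tau_1\otimes(\tau_2\otimes\tilde\theta\circ\det)$. Here $\tau_1,\tau_2$ are unramified, and $\tilde\theta$ extends $\theta$ with $\tilde\theta(\varpi_w)=1$. By Frobenius reciprocity, the twist of this representation by $\delta_{MN}^{1/2}$ is a quotient of the Jacquet module. On the line spanned by the product of the spherical vectors, $\Delta_w$ acts by $\theta$, and $A_j$ and $B_j$ act by
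\[ q_w^{-j(j-1)/2}e_j(\gamma_1,\dots,\gamma_{n-b})\quad\text{and}\quad q_w^{j(2n-j-1)/2}e_j(\gamma_{n-b+1}^{-1},\dots,\gamma_n^{-1}). \]
The exponents are integers and $q_w\equiv1\pmod p$. Eigenvalues that occur in a quotient of the finite-dimensional space $\Pi_w^{U_1(w)}$ also occur in the space itself.
\end{proof}

\begin{prop}\label{control}
Let $h=\dim_\F H^*(Y_U,\V/\lambda)$, and let $g\in\T_\W$ annihilate $H^*(Y_U,\V)_\m$. For every Taylor--Wiles datum there are $c_1,\dots,c_h$ in the augmentation ideal of $\OO[\Delta_Q]$ such that
\[ g^{2h}+c_1g^{2h-2}+\dots+c_h=0\quad\text{on }H^*(Y_{U_1(Q)},\V)_{\m,\n}. \]
\end{prop}
\begin{proof}
Let $\n_0$ be the maximal ideal generated by $\lambda$ and the $T_{w,i}-e_i(\beta)$, for $w\in Q$. We first show that pullback followed by projection is an isomorphism
\begin{equation}\label{old}
H^*(Y_U,\V)_{\n_0}\longrightarrow H^*(Y_{U_0(Q)},\V)_\n ,
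\end{equation}
and that the same holds with coefficients $\V/\lambda$. The map comes from a map of perfect complexes over $\OO$, so it suffices to treat $\V/\lambda$. We write the argument for one place $w$; for several places take products of the groups below.

Let $C$ be the cohomology of $\V/\lambda$ with Iwahori level at $w$. As $q_w\equiv1\pmod p$, the Iwahori--Hecke algebra over $\F$ is the group algebra $\F[X_1^{\pm1},\dots,X_n^{\pm1}]\rtimes S_n$. Put $S'=S_{n-b}\times S_b$. The indices of the Iwahori subgroup in $\GL_n(\OO_w)$ and $U_0(w)$ are congruent to $|S_n|$ and $|S'|$, which are prime to $p$. So the cohomology at these levels is $C^{S_n}$ and $C^{S'}$. The operators $T_{w,i}$, $A_j$, $B_j$ act as
\[ e_i(X_1,\dots,X_n),\qquad e_j(X_1,\dots,X_{n-b}),\qquad e_j(X_{n-b+1}^{-1},\dots,X_n^{-1}). \]
Let $C_{\beta'}$ be the generalized eigenspace of $(X_1,\dots,X_n)$ with eigenvalue $\beta'$. The two sides of \eqref{old} become
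\[ \Big(\bigoplus_{\beta'\in S_n\beta}C_{\beta'}\Big)^{S_n}\qquad\text{and}\qquad\Big(\bigoplus_{\beta'\in S'\beta}C_{\beta'}\Big)^{S'}. \]
The stabilizer of $\beta$ in $S_n$ lies in $S'$. So both project isomorphically onto the invariants of this stabilizer in $C_\beta$, which proves the claim.

The cover $Y_{U_1(Q)}\to Y_{U_0(Q)}$ is Galois with group $\Delta_Q$. So $R\Gamma(Y_{U_1(Q)},\V)$ is a perfect complex over $\OO[\Delta_Q]$, and its derived invariants are $R\Gamma(Y_{U_0(Q)},\V)$, compatibly with our operators. Represent its summand at $(\m,\n)$ by a minimal complex $\mathcal C$ of finite free $\OO[\Delta_Q]$-modules, and represent $g$ by a chain map. Let $I$ be the augmentation ideal. The norm map identifies $\mathcal C/I\mathcal C$ with $\mathcal C^{\Delta_Q}$. By \eqref{old} and minimality, the total rank of $\mathcal C$ is at most $h$, and $g$ annihilates the cohomology of $\mathcal C/I\mathcal C$.

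Over a discrete valuation ring, an endomorphism of a perfect complex that vanishes on cohomology has square zero in the derived category. So $g^2$ is null-homotopic on $\mathcal C/I\mathcal C$. Lifting the homotopy, we see that $g^2$ is homotopic to an endomorphism of $\mathcal C$ whose matrix has entries in $I$. Apply the Cayley--Hamilton theorem to this matrix, and multiply by a power of the variable to reach degree $h$.
\end{proof}

\section{The remaining places}
We now prove Theorem \ref{main}. Its hypotheses imply $(*)$. Let $\Pi$ be the normalized descent, and fix a place $w_0\notin\Sigma$ of $E$. We must show that $P_{w_0}(\Pi)=P_{w_0}(r)$. By \eqref{power} we may assume $d_{w_0}>1$. Then $\zeta_p\notin F$, and $w_0$ has degree one over the place $v_0$ of $F$ below it. Let $\ell_0$ be the residue characteristic of $v_0$.

\begin{lem}\label{reduce}
We may assume the following.
\begin{enumerate}
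\item[(a)] $F$ is an imaginary CM field, $F/F^+$ is unramified at all finite places, and $4\mid[F^+:\Q]$.
\item[(b)] $\pi^c\cong\pi^\vee$.
\item[(c)] The places of $F^+$ above $p\ell_0$, and those below the ramified places of $\pi$, split in $F$.
\end{enumerate}
\end{lem}
\begin{proof}
We choose distinct primes $\ell_1,\ell_2,\ell_3\equiv3\pmod4$ outside $\Sigma$, such that $\ell_0$ splits in each $\Q(\sqrt{-\ell_i})$. After choosing $\ell_1$, we can find an algebraic Hecke character $\xi$ of $F(\sqrt{-\ell_1})$, unramified above $\ell_0$, which twists the base change of $\pi$ into a conjugate self-dual representation \cite[Lemma 4.1.4]{CHT}. Choose $\ell_2$ so that the primes in $\Sigma$ and the primes above which $\xi$ ramifies also split in $\Q(\sqrt{-\ell_2})$. Put $F'=F(\sqrt{-\ell_1},\sqrt{-\ell_2},\sqrt{-\ell_3})$.

Then $F'$ and $\pi'=\pi_{F'}\otimes\xi$ satisfy (a)--(c). The field $F'$ is linearly disjoint over $F$ from every extension unramified outside $\Sigma$. So $EF'/F'$ is $p$-radical, and the adequacy hypothesis, which is insensitive to twisting, persists. Enlarge $\Sigma$ by the $\ell_i$ and the primes above which $\xi$ ramifies. It still omits $\ell_0$. The normalized descent of $\pi'$ is $\Pi_{EF'}\otimes\xi$. Since $w_0$ splits completely in $EF'$, the desired equality at $w_0$ is equivalent to the one at a place of $EF'$ above it.
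\end{proof}

Take $\OO$ large enough that $r$ is defined over it and $\F$ contains the eigenvalues of all elements of $\bar r(G_F)$. We enlarge it further when needed. Put $A_0=r(\Frob_{v_0})$. We recall the standard Taylor--Wiles system over $F$ in the form that we need.

\begin{prop}\label{tw}
There are integers $s\ge0$ and $t,\mu\ge1$, and a complete Noetherian local flat $\OO$-algebra $R'$ with $\dim R'+n^2\le1+s+t$, such that for every $N\ge1$ we have:
\begin{itemize}
\item a finite set $Q_N$ of places $v\notin\Sigma$ of $F$ with $q_v\equiv1\pmod{p^N}$;
\item a product $\Delta_N$ of $s$ cyclic $p$-groups, each of order at least $p^N$;
\item a local $\OO[\Delta_N]$-algebra $R_N$ with residue field $\F$, and a lifting $r_N:G_F\to\GL_n(R_N)$ of $\bar r$ that is unramified outside $\Sigma\cup Q_N$;
\item a faithful $R_N$-module $M_N$ that is free of rank $\mu$ over $\OO[\Delta_N]$.
\end{itemize}
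These have the following properties.
\begin{enumerate}
\item For $v\in Q_N$ we have $r_N|_{G_{F_v}}=\rho'_v\oplus\rho''_v$. Here $\rho'_v$ is unramified, and $\rho''_v$ lifts one generalized eigenspace of $\bar r(\Frob_v)$. Inertia acts on $\rho''_v$ by the scalar $\delta_v\circ\Art^{-1}$, for a homomorphism $\delta_v:\Delta_v\to\Delta_N$.
\item For every $\OO$-algebra homomorphism $x:R_N\to\Qb$ we have $x\circ r_N\cong r(\pi_x)$, where $\pi_x$ is a conjugate self-dual cuspidal representation with the infinitesimal character of $\pi$. It is unramified outside $\Sigma\cup Q_N$, and its conductor above $\Sigma$ is bounded independently of $N$ and $x$. There is a homomorphism $x_N^0$, trivial on $\Delta_N$, with $\pi_{x_N^0}=\pi$.
\item Let $Y$ be an $n\times n$ matrix of variables and $R_\infty=R'[[Y]]$. There is a surjection $R_\infty\to R_N[[y_1,\dots,y_t]]$ that takes $A_0+Y$ to a conjugate of $r_N(\Frob_{v_0})$.
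\end{enumerate}
\end{prop}
\begin{proof}
This is the construction in the proof of \cite[Theorem 6.8]{Th1}; see \cite[Appendix A]{LLLM} for arbitrary level. We indicate how to read off the statement.

By (a)--(c) and \cite{Lab}, $\pi$ descends to a definite unitary group that is quasi-split at all finite places. Let $S_0$ be the set of places of $F^+$ above $p$ or below a ramified place of $\pi$. Fix a sufficiently small level, hyperspecial outside $S_0$, at which the descent has fixed vectors. Frame the deformation problem at $S_0$ and at the place below $v_0$, so that $t=n^2(|S_0|+1)$.

Adequacy gives sets of $s$ Taylor--Wiles places of $F^+$ \cite[Proposition 4.4]{Th1}. The corrected statement \cite[Proposition 7.1]{Th2} requires $\zeta_p\notin F$, which holds. Let $Q_N$ consist of the places of $F$ above them. The module $M_N$ is the summand of the algebraic modular forms with Taylor--Wiles level that is constructed in \cite{Th1}. It is free over $\OO[\Delta_N]$, and its coinvariants are the forms of the original level localized at $\bar r$. Let $R_N$ be the image of the deformation ring in $\mathrm{End}(M_N)$. This ring is reduced and flat over $\OO$. Property 1 is the local deformation condition at one place of each conjugate pair, and follows at the other by conjugate self-duality. Property 2 follows from base change \cite{Lab} and the irreducibility of $\bar r$.

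By the choice of $Q_N$, the ring $R_N[[y_1,\dots,y_t]]$ is topologically generated by $s-[F^+:\Q]n(n-1)/2$ elements over the completed tensor product of the local lifting rings. At $v_0$ we may use the ring $\OO[[Y]]$ of unramified liftings. At a place of $S_0$ prime to $p$ we may use the maximal reduced flat quotient of the lifting ring, which has dimension $1+n^2$. At a place $v\mid p$, all the $r(\pi_x)$ have the same Hodge--Tate weights and become semistable over one fixed finite extension. So we may use Kisin's ring \cite{Ki}, which is flat of dimension $1+n^2+[F_v^+:\Q_p]n(n-1)/2$. Let $R'$ be the power series ring on the above generators over the completed tensor product of the rings at $S_0$. Then $\dim R'=1+s+n^2|S_0|$.
\end{proof}

Each $\pi_x$ satisfies $(*)$, once $\Sigma$ is enlarged by the residue characteristics of $Q_N$. Let $\Pi_x$ be its normalized descent. The number $\varepsilon$ of Proposition \ref{cong} is the same for all $N$ and $x$.

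The $\Pi_x$ have the same infinitesimal character as $\Pi$. They are unramified outside $\Sigma$ and the places above $Q_N$. Their conductors above $\Sigma$ are bounded. Indeed, their local parameters restrict over $L$ to those of $\pi_x$, so they are all trivial on a fixed ramification subgroup. We can therefore fix one lattice $\V$ in an algebraic representation for which all the $\Pi_x$ are cohomological, and one level $U$ such that all of them have $U_\Sigma$-fixed vectors.

For a system $\varphi$ of Hecke eigenvalues in $H^*(Y_U,\V)\otimes\Qb$, consider the conditions
\begin{equation}\label{test}
P_w(\varphi)^{[d_w]}=P_w(r)^{[d_w]},\qquad P_w(\varphi)\text{ reduces to }P_w(\bar r).
\end{equation}
There are finitely many such systems. So there is a finite set $\W\ni w_0$ of places outside $\Sigma$ such that a system which satisfies \eqref{test} on $\W$ satisfies it for all $w\notin\Sigma$.

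A system that satisfies \eqref{test} on $\W$ is the system of $\Pi$. Indeed, it comes from an isobaric sum whose base change to $L$ agrees with $\pi_L$ almost everywhere. As $\pi_L$ is cuspidal, the sum has only one term \cite{JS}. It is therefore a normalized descent, and Proposition \ref{unique} applies.

For a representation $\rho$ of $G_F$ unramified below $\W$, let $\varphi_\rho$ be the homomorphism on $\T_\W$ that sends $P_w(X)$ to $P_w(\rho)$. Put $\m=\ker\varphi_{\bar r}$. Let $\T'\subset\T_\W$ be the $\OO$-subalgebra generated by the $T_{w_0,i}$ and the coefficients of the $P_w(X)^{[d_w]}$ for $w\in\W$.

\begin{prop}\label{key}
If $g\in\T'$ annihilates $H^*(Y_U,\V)_\m$, then $\varphi_r(g)=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
The restriction of $\varphi_r$ to $\T'$ factors through the image of $\T'$ in the endomorphisms of $H^*(Y_U,\V)_\m$. The image of the full Hecke algebra is finite over $\OO$. By lying over, $\varphi_r|_{\T'}$ extends to a system of eigenvalues $\varphi$ in $H^*(Y_U,\V)_\m\otimes\Qb$. This system satisfies \eqref{test} on $\W$, so it is the system of $\Pi$. Since $\T'$ contains the $T_{w_0,i}$, we get $P_{w_0}(\Pi)=P_{w_0}(r)$.
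\end{proof}

For the proof of Proposition \ref{key} we need an elementary fact about $\Lambda=\OO[[\Z_p^s]]$.

\begin{lem}\label{gauss}
If $c\in\Lambda$ is not divisible by $\lambda$, then $\inf_\psi\val\psi(c)=0$, where $\psi$ runs over the characters of $\Z_p^s$ of finite order.
\end{lem}
\begin{proof}
Write $\Lambda=\OO[[Z_1,\dots,Z_s]]$. Among the monomials of $c\bmod\lambda$, let $Z^a$ be the least in lexicographic order, reading from the last variable. Choose powers $k_1,\dots,k_s$ of $p$ with $k_i>\sum_{j<i}a_jk_j$, and substitute $(1+Z)^{k_i}$ for $1+Z_i$. Modulo $\lambda$ this sends $Z_i$ to $Z^{k_i}$, and $Z^a$ is the only monomial of least degree $k=\sum a_ik_i$. So the value of $c$ at $Z=\zeta-1$ has valuation $k\val(\zeta-1)$ when $\zeta$ has large $p$-power order. This tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Since $q_v\ge p^N$ for $v\in Q_N$, we may take $N$ so large that the residue characteristics of $Q_N$ differ from those of $\W$.

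\emph{Step 1: a relation at the points where $\Theta$ is nearly a unit.} Let $Q$ be the set of places of $E$ above $Q_N$. Each $w\in Q$ splits completely in $L$, and $f(w/v)$ is a power of $p$. So distinct eigenvalues of $\bar r(\Frob_v)$ give distinct eigenvalues of $\bar r(\Frob_w)$. List the latter with those from $\rho''_v$ last. This makes $Q$ into a Taylor--Wiles datum. The maps $\delta_v\circ\mathrm{Norm}$ give a homomorphism $\Delta_Q\to\Delta_N$.

Apply Proposition \ref{control} to $g$, and let $c_{N,i}\in\OO[\Delta_N]$ be the images of the $c_i$. They lie in the augmentation ideal. Define two elements of $R_N$:
\[ \Theta_N=\Theta\big(r_N(\Frob_{v_0})\big),\qquad
\Gamma_N=\varphi_{r_N}(g)^{2h}+\sum_{i=1}^hc_{N,i}\,\varphi_{r_N}(g)^{2(h-i)} . \]
We claim that for every $x:R_N\to\Qb$,
\begin{equation}\label{dichotomy}
\val x(\Theta_N)<\varepsilon\quad\Longrightarrow\quad x(\Gamma_N)=0 .
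\end{equation}

Let $w\in Q$. Since $w$ splits in $L$, the parameter of $\Pi_{x,w}$ is the restriction of that of $\pi_{x,v}$. By local-global compatibility and property 1, Lemma \ref{vector} applies to $\Pi_{x,w}$, with $\theta=x\circ\delta_v\circ\mathrm{Norm}$. As $\Pi_x$ is normalized, it gives an eigenvector in $H^*(Y_{U_1(Q)},\V)_{\m,\n}\otimes\Qb$. If $g_x$ is the eigenvalue of $g$ on $\Pi_x$, Proposition \ref{control} gives
\[ g_x^{2h}+\sum_{i=1}^hx(c_{N,i})\,g_x^{2(h-i)}=0 . \]
Now suppose $\val x(\Theta_N)<\varepsilon$. Proposition \ref{separated} gives $P_{w_0}(\Pi_x)=P_{w_0}(x\circ r_N)$. Together with \eqref{power}, this shows that $\T'$ acts on $\Pi_x$ through $x\circ\varphi_{r_N}$. So $g_x=x(\varphi_{r_N}(g))$, which proves \eqref{dichotomy}.

\emph{Step 2: passage to the limit.} Choose surjections $\Z_p^s\to\Delta_N$ with kernel inside $p^N\Z_p^s$. Choose $\OO[\Delta_N]$-bases of the $M_N$, and lift the matrices of $\Theta_N$ and $\Gamma_N$ to $\Lambda$. Since $\Lambda$ is compact, we may pass to a subsequence along which they converge to $\mu\times\mu$ matrices $\Theta_\infty$ and $\Gamma_\infty$. We claim that
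\begin{equation}\label{unit}
\det\Theta_\infty\not\equiv0\pmod\lambda .
\end{equation}

Let $S=(\Lambda/\lambda)[[y_1,\dots,y_t]]$, a power series ring over $\F$ in $s+t$ variables. Let $\mathfrak b$ be its maximal ideal, and let $\mathcal N$ be the cokernel of $\Theta_\infty$ on $S^\mu$. Put $\mathcal M_N=(M_N/\lambda)[[y_1,\dots,y_t]]$. For fixed $j$ and large $N$ we have
\[ \mathcal N/\mathfrak b^j\mathcal N\cong\mathcal M_N/(\Theta_N,\mathfrak b^j)\mathcal M_N . \]
By property 3, $\mathcal M_N$ is an $R_\infty$-module, and $\Theta(A_0+Y)$ acts on it as $\Theta_N$. The quotient $\mathcal M_N/\mathfrak b\mathcal M_N$ has dimension $\mu$. So $\mathcal M_N$ is generated by $\mu$ elements over $R_\infty$, and $\m_\infty^{\mu j}\mathcal M_N\subset\mathfrak b^j\mathcal M_N$, where $\m_\infty$ is the maximal ideal of $R_\infty$. Therefore
\[ \dim_\F\mathcal N/\mathfrak b^j\mathcal N\le\mu\cdot\operatorname{length}R_\infty/\big(\lambda,\Theta(A_0+Y),\m_\infty^{\mu j}\big). \]

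The polynomial $\Theta(A_0+Y)$ is nonzero in $\F[[Y]]$, so it is not a zero divisor in $(R'/\lambda)[[Y]]$. As $R'$ is flat over $\OO$, the ring $R_\infty/(\lambda,\Theta(A_0+Y))$ has dimension $\dim R'+n^2-2\le s+t-1$. Hence $\dim_\F\mathcal N/\mathfrak b^j\mathcal N=O(j^{s+t-1})$. So $\mathcal N$ is a torsion $S$-module, which proves \eqref{unit}.

\emph{Step 3: $\Gamma_\infty$ is nilpotent.} Let $c\in\Lambda$ be a non-leading coefficient of the characteristic polynomial of $\Gamma_\infty$. Let $\psi$ be a character of $\Z_p^s$ of finite order with $\val\psi(\det\Theta_\infty)<\varepsilon$. For large $N$, $\psi$ factors through $\Delta_N$, and the determinant of $\Theta_N$ on $M_N\otimes_\psi\Qb$ has valuation less than $\varepsilon$. Its eigenvalues $x(\Theta_N)$ are integral, so each has valuation less than $\varepsilon$. By \eqref{dichotomy}, $\Gamma_N$ is nilpotent on $M_N\otimes_\psi\Qb$. Letting $N$ grow, we find $\psi(c)=0$.

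It follows that, for every $\psi$ of finite order and every $j\ge1$,
\[ \val\psi\big(c\,(\det\Theta_\infty)^j\big)\ge j\varepsilon . \]
Suppose $c\ne0$, and write $c=\lambda^kc'$ with $c'$ not divisible by $\lambda$. The ring $\Lambda/\lambda$ is a domain, so by \eqref{unit} the element $c'(\det\Theta_\infty)^j$ is not divisible by $\lambda$ either. Lemma \ref{gauss} gives $k\val(\lambda)\ge j\varepsilon$ for all $j$, which is impossible. So $\Gamma_\infty$ has characteristic polynomial $X^\mu$.

\emph{Step 4: return to $\pi$.} The homomorphism $x_N^0$ kills the $c_{N,i}$, so $x_N^0(\Gamma_N)=\varphi_r(g)^{2h}$. This number is independent of $N$, and it is an eigenvalue of $\Gamma_N$ on the $\Delta_N$-coinvariants of $M_N\otimes\Qb$. The characteristic polynomials of $\Gamma_N$ on these spaces converge to $X^\mu$. Hence $\varphi_r(g)^{2h}=0$, and so $\varphi_r(g)=0$.
\end{proof}

\begin{thebibliography}{BLGGT}

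\bibitem{ACC} Allen, Calegari, Caraiani, Gee, Helm, Le Hung, Newton, Scholze, Taylor, Thorne,
\textit{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem{AC} Arthur, Clozel,
\textit{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem{Ash} Ash,
\textit{Smith theory and Hecke operators}, J. Algebra 259 (2003).

\bibitem{BLGGT} Barnet-Lamb, Gee, Geraghty, Taylor,
\textit{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{BK} Bushnell, Kutzko,
\textit{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998).

\bibitem{CG} Calegari, Geraghty,
\textit{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{Ca} Caraiani,
\textit{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \textit{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

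\bibitem{Ch} Chenevier,
\textit{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol. 1, Cambridge University Press, 2014.

\bibitem{Cl} Clozel,
\textit{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{CHT} Clozel, Harris, Taylor,
\textit{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{CR} Clozel, Rajan,
\textit{Solvable base change}, J. Reine Angew. Math. 772 (2021).

\bibitem{Di} Dieulefait,
\textit{Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. 104 (2015).

\bibitem{Fr} Franke,
\textit{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

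\bibitem{HLTT} Harris, Lan, Taylor, Thorne,
\textit{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem{HT} Harris, Taylor,
\textit{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem{JPSS} Jacquet, Piatetski-Shapiro, Shalika,
\textit{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris 292 (1981).

\bibitem{JS} Jacquet, Shalika,
\textit{On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).

\bibitem{KT} Khare, Thorne,
\textit{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).

\bibitem{Ki} Kisin,
\textit{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Lab} Labesse,
\textit{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

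\bibitem{Lan} Langlands,
\textit{Base change for $\GL(2)$}, Ann. of Math. Studies 96, 1980.

\bibitem{LLLM} Le, Le Hung, Levin, Morra,
\textit{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem{MT} Miagkov, Thorne,
\textit{Automorphy lifting with adequate image}, Forum Math. Sigma 11 (2023).

\bibitem{NT} Newton, Thorne,
\textit{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem{PT} Patrikis, Taylor,
\textit{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. 151 (2015).

\bibitem{Sch} Scholze,
\textit{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem{Th1} Thorne,
\textit{On the automorphy of $l$-adic Galois representations with small residual image}, with an appendix by Guralnick, Herzig, Taylor and Thorne, J. Inst. Math. Jussieu 11 (2012).

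\bibitem{Th2} Thorne,
\textit{A 2-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. 285 (2017).

\bibitem{TV} Treumann, Venkatesh,
\textit{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem{Wa} J. Wang,
\textit{Strong Artin conjecture for generalized octahedral representations in $\GL_3$}, arXiv:2609.38231.

\end{thebibliography}
\end{document}
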